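\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title{\bf Large subcritical clusters in planar percolation and
random polyominoes have density zero}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}\footnotesize
{\bf Abstract:} We prove that a subcritical site percolation cluster on
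$\Z^2$, conditioned to have $n$ sites, is not compact. Most of its sites
see a density at most $(\log\rho)^{-\alpha}$ at scale $\rho$, and its
diameter exceeds $\sqrt n$ by a power of $\log n$. The same holds for a
uniformly random polyomino. The diameter bound carries over to the
maximal subcritical cluster in a box.
\end{quote}

\section{Introduction and main results}

Van der Hofstad and Redig \cite{HR} reduced the study of the maximal
non-critical cluster in a box to that of a single cluster of
exceptionally large size. Above the critical point, the geometry of such
a cluster is understood: it is a Wulff droplet of positive density. Below
the critical point, it has been predicted since the 1970s to be a
branched polymer of density zero \cite{PS,Sta}. This is the picture
behind the tail $An^\theta e^{-\zeta n}$ conjectured in \cite{HR}.
However, as far as we know, it has not been excluded in the plane that a
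subcritical cluster of $n$ sites, or a uniform polyomino of $n$ cells,
fills a positive fraction of a square.

In this paper we exclude this, for every subcritical $p$ and with a rate.
The proof cuts a cluster into pieces and counts the ways of attaching
extra branches to them. In a dense cluster these branches would run into
other pieces, and their absence is too expensive. To show that enough
branches are available we use a general fact about random planar trees:
when such a tree of diameter $R$ is cut at a random point of its
backbone, the two halves share at least $c\log R$ bits of information.

\subsection{The model}

An \emph{animal} is a finite non-empty subset of $\Z^2$ that is connected
by nearest-neighbour edges. We write $\partial A$ for the set of sites
outside $A$ with a neighbour in $A$, and $\bar A=A\cup\partial A$.
Distances are in the maximum norm, and $B_n=[-n,n]^2\cap\Z^2$. The
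\emph{left endpoint} of an animal is its lexicographically first site.
Let $\cA$ be the set of animals with left endpoint $0$, and let $\cA_n$
consist of those with $n$ sites.

Under $\PP_p$, sites are occupied independently with probability $p$. The
cluster of the origin is $\cC(0)$, and $p_c$ is the critical value. Put
$q=1-p$. For $0\le p<p_c$, let $\mu_n$ be the probability measure on
$\cA_n$ with
\[
 \mu_n(A)\propto q^{|\partial A|}.
\]
For $p>0$ this is the law of $\cC(0)$, up to translation, given that
$|\cC(0)|=n$. For $p=0$ it is the uniform law on polyominoes with $n$
cells. Define $z=z(p)$ and the \emph{weight} $w$ by
\begin{equation}\label{w}
 \frac1z=\lim_{n\to\infty}\Big(\sum_{A\in\cA_n}q^{|\partial A|}\Big)^{1/n},
 \qquad w(A)=z^{|A|}q^{|\partial A|}.
\end{equation}
Thus $1/z(0)$ is Klarner's constant. For $p>0$ we have $z=pe^{\zeta}$,
where
\begin{equation}\label{zeta}
 \zeta=-\lim_{n\to\infty}\frac1n\log\PP_p(|\cC(0)|=n)>0 .
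\end{equation}
The positivity of $\zeta$ for $p<p_c$ is classical \cite{Gri,Kes}. It is
the only result on percolation that we use.

\subsection{Main results for site percolation and polyominoes}

All constants may depend on $p$. Our main result bounds the density seen
from a typical site.

\begin{theorem}\label{t-density}
Fix $p\in[0,p_c)$. There exist $\alpha>0$ and $\rho_0$ such that the
following holds for all integers $\rho,n$ with
$\rho_0\le\rho\le\sqrt n$. With $\mu_n$-probability at least
$1-e^{-n^{7/8}}$, all but at most $ne^{-\sqrt{\log\rho}}$ sites $x\in A$
satisfy
\begin{equation}\label{sparse}
 |A\cap(x+B_\rho)|\le\rho^2(\log\rho)^{-\alpha}.
\end{equation}
\end{theorem}

It has a global and a local consequence.

\begin{theorem}\label{t-diam}
Fix $p\in[0,p_c)$. For large $n$,
\[
 \mu_n\big(\diam A\ge\sqrt n\,(\log n)^{\alpha/3}\big)\ge1-e^{-n^{7/8}}.
\]
Moreover, every subsequential weak limit of $A$ under $\mu_n$, seen from
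a uniformly chosen site of $A$, has density zero almost surely.
\end{theorem}

We next return to the setting of \cite{HR}. Declare all sites outside
$B_n$ vacant, and let $\mathcal M_n$ be the maximal size of a cluster.

\begin{theorem}\label{t-max}
Fix $p\in(0,p_c)$. With probability tending to one, every cluster of size
$\mathcal M_n$ has diameter at least
$\sqrt{\mathcal M_n}\,(\log\mathcal M_n)^{\alpha/3}$.
\end{theorem}

Finally, consider one animal confined to a box, with fugacity $ze^h$
above the critical value $z$. Its density does not jump at $h=0$.

\begin{theorem}\label{t-cont}
Fix $p\in[0,p_c)$. Choose an animal $A\subseteq B_n$ with probability
proportional to $e^{h|A|}w(A)$. There is a constant $C$ such that, for
every sufficiently small $h>0$, the probability that
$|A|\le C(\log(1/h))^{-\alpha}|B_n|$ tends to one as $n\to\infty$.
\end{theorem}

\subsection{Discussion of the results}

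\subsubsection{The size exponent}
The diameter under $\mu_n$ is believed to be of order $n^\nu$, with
$\nu\approx0.641$ \cite{JG}. We do not prove that $\nu>1/2$: our gain
over the trivial bound $\sqrt n-1$ is logarithmic. Nor do we prove the
conjectured form of the cluster size tail. Planarity is essential to the
argument, which says nothing about $d\ge3$.

\subsubsection{Earlier work on lattice animals}
Exponential growth rates go back to Klarner \cite{Kla} and to Kunz and
Souillard \cite{KS}. Pattern theorems and ratio limit theorems are due to
Madras \cite{Mad99} and to van der Hofstad and Kager \cite{HK}. They
establish the subcritical assumption made in \cite{HR}; see \cite{MP} for
a recent account. These theorems concern patterns of fixed size and are
compatible with positive density. In high dimensions, the lace expansion
gives $\nu=1/4$ for lattice trees \cite{HS}. For a particular continuum
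model, exact formulas are available in dimensions two and three
\cite{BI,KW}. They have no known counterpart for polyominoes.

Several of our tools have precedents. Joining two clusters by sliding one
against the other is due to Madras \cite{Mad95}. Hammond \cite{Ham}
showed for polygons how to exploit a bound on the number of places where
a join can be undone. Lower bounds obtained by cutting a tree into pieces
appear in \cite{JvR}, and Lemma \ref{l-first} is a finite-size criterion
in the tradition of Hammersley \cite{Hsl}. Lemma \ref{l-cut} uses the
idea of reading one exploration from several independent configurations,
as in proofs of the BK inequality \cite{BK,Gla}. Inserting optional
decorations at many places is the standard device of pattern theorems. We
have not met the information bound, Theorem \ref{t-info}, elsewhere.

\subsubsection{Supercritical clusters and other models}
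A large finite supercritical cluster in the plane has positive density,
and its diameter is of order $\sqrt n$ (see \cite{ACC} for bond
percolation). Thus the maximal clusters on the two sides of $p_c$ differ
in shape as well as in size. The question whether a random connected set
can be space-filling has also been raised for critical self-avoiding walk
\cite{DKY} and for diffusion-limited aggregation \cite{DJ}.

\subsubsection{Organization}
Section 2 explains the idea of the proof. Section 3 states the general
estimates on weights from which the theorems follow. Section 4 contains
the proofs.

\section{Hairs and holes: heuristics}

Cut a large animal into pieces of diameter about $L$. If the pieces are
allowed to overlap, the total weight grows by at most a factor $L^C$ per
piece. Now suppose that a branch of diameter about $r\ll L$, which we
call a \emph{hair}, can be attached at any exposed place of a piece, at a
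bounded cost. A piece has about $L/r$ such places. Wherever the hair
would meet another piece, the animal loses a constant factor relative to
the overlapping system. This can therefore happen at only $O(\log L)$
places per piece, and at the other places there is a hole of size $r$.
With $L\approx r\log r$, we find that holes of size $r$ take up a
fraction $1/\log r$ of the neighbourhood of the animal. Summing over
$r=2^j\le\rho$ gives a density $\exp(-c\sum_j1/j)\approx(\log\rho)^{-c}$.

It remains to attach hairs at a bounded cost. Let $\beta$ be the total
weight of the animals of diameter about $r$. Such an animal can be slid
against a piece at $r$ different heights, which gives a weight $\beta r$.
This must be divided by the number of ways of undoing the join. We will
show that these two quantities are comparable at scales where $\beta r$
is growing. The decomposition into pieces only gives $\beta r\ge c$. The
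missing growth comes from the information bound, which improves this to
$\beta r\ge r^\eps$.

The proof thus has three ingredients:
\begin{enumerate}
\item The information bound, and the resulting lower bound on $\beta$.
\item The construction of hairs of prescribed shape at sufficiently many
scales.
\item The count of blocked places and of holes.
\end{enumerate}

\section{General results}

From now on $p\in[0,p_c)$ is fixed. The letters $c,C$ denote positive
constants whose values may change from line to line.

\subsection{The weights}

For $\cF\subseteq\cA$, put $w(\cF)=\sum_{A\in\cF}w(A)$. Families of
animals are always counted up to translation unless positions are
specified. Let $b_n=w(\cA_n)$. Placing the left endpoint of one animal
immediately to the right of the last site of another gives
$b_{n+m}\ge b_nb_m$. Hence the limit in (\ref{w}) exists, and
\begin{equation}\label{bn}
 b_n\le1,\qquad b_n^{1/n}\to1 .
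\end{equation}
The \emph{width} and \emph{height} of an animal are the diameters of its
two coordinate projections. We define
\[
 \beta(r,R)=w\big(\{A\in\cA: r\le\diam A\le R\}\big).
\]
By (\ref{bn}), $\beta(0,R)\le(R+1)^2$.

\subsection{The information bound}

Fix an order on the four lattice directions, and explore an animal $A$ by
depth-first search from its left endpoint. That is, from the current site
we examine in order the neighbours not examined before, move to a
neighbour as soon as it belongs to $A$, and backtrack when none is left.
Every site of $\bar A$ other than the left endpoint is examined exactly
once.

The search makes $A$ a rooted tree. Every site counts as its own ancestor
and descendant unless we say \emph{strict}. The \emph{limb} $A[v]$ is the
set of descendants of $v$. The tree has the following property:
\begin{equation}\label{her}
 \begin{gathered}
 \text{if the strict descendants of a site are deleted, the tree}\\
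 \text{of the remaining animal is the restriction of the tree of $A$.}
 \end{gathered}
\end{equation}
Indeed, the deleted sites are examined only between the arrival at that
site and the backtracking from it.

Let $U$ be a random element of $\cA$ with width at least $R$ and diameter
at most $8R$. Let $\gamma$ be the path in its tree from $0$ to the
lexicographically last site. For $0\le t\le R$, let $\gamma_t$ be the
first site of $\gamma$ with abscissa $t$, and put
\[
 F_t=U[\gamma_t],\qquad A_t=(U\setminus F_t)\cup\{\gamma_t\}.
\]
Both are regarded as subsets of $\Z^2$, not up to translation. We write
$H$ for entropy and $I$ for mutual information, with natural logarithms.

\begin{theorem}[Information bound]\label{t-info}
Let $T$ be uniform on the integers in $[R/4,R/2]$ and independent of $U$.
There are absolute constants $c>0$ and $R_0$ such that, for $R\ge R_0$
and whatever the law of $U$,
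\[
 I(A_T;F_T)\ge c\log R .
\]
\end{theorem}

\subsection{Main results}

\begin{proposition}[Weight of one scale]\label{p-slack}
There is an $\eps>0$ such that $\beta(R/4,16R)\ge R^{-1+\eps}$ for all
large integers $R$.
\end{proposition}

Let $\cD_{n,\rho}$ be the set of $A\in\cA_n$ in which more than
$ne^{-\sqrt{\log\rho}}$ sites violate (\ref{sparse}).

\begin{theorem}[Weight of dense animals]\label{t-main}
There exist $\alpha>0$ and $\rho_0$ such that, for $\rho\ge\rho_0$ and
$n\ge\rho^2$,
\[
 w(\cD_{n,\rho})\le\exp\big(-2n\rho^{-1/4}\big).
\]
\end{theorem}

\section{Proofs}

\subsection{Preparations}

Let $A\in\cA$ and let $V\subseteq A\setminus\{0\}$ have $m$ elements,
called \emph{cuts}. For $v\in V\cup\{0\}$, the \emph{piece} $P_v$
consists of $v$ and the sites whose last strict ancestor in $V\cup\{0\}$
is $v$. Each cut lies in two pieces, and every other site lies in one.
With $N=\sum_v|\partial P_v|-|\partial A|$, we have
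\begin{equation}\label{prod}
 \prod_vw(P_v)=z^mq^Nw(A).
\end{equation}

An \emph{assembly} is a rooted tree whose nodes are distinct sites $v$,
with root $0$, together with animals $X_v\subseteq\Z^2$ such that $X_v$
contains $v$ and the children of $v$. These animals may overlap. The size
of the assembly is $\sum_v|X_v|$ and its weight is $\prod_vw(X_v)$. The
pieces of $(A,V)$ form an assembly.

\begin{lemma}[Counting assemblies]\label{l-ass}
The assemblies of size $n$ with $m+1\ge2$ nodes have total weight at most
$(en/m)^{4m}$.
\end{lemma}

\begin{proof}
List the nodes depth-first, with siblings in lexicographic order. There
are at most $\binom nm$ lists of sizes, and for each list the shapes have
total weight at most one. The positions of the nodes in their own animals
can be chosen in $\prod_v|X_v|\le(n/m)^{m+1}$ ways. Their positions in
the animals of their parents form an $m$-subset of a set of size $n$.
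This subset gives the number of children of each node, and hence the
tree.
\end{proof}

For $p>0$, the factor $q^N$ in (\ref{prod}) represents an attraction
between pieces. The next lemma shows that it is more than compensated
when $p<p_c$. Put $\hat\beta(r,D)=\beta(r,2D)+D^{-2}$.

\begin{lemma}[Cutting]\label{l-cut}
There is an $a>0$ with the following properties, for $m\ge1$.
\begin{enumerate}
\item[(i)] The sum of $w(A)q^{-aN}$ over all $(A,V)$ with $|A|=n$ and
$|V|=m$ is at most $(Cn/m)^{4m}$.
\item[(ii)] Consider the pairs $(A,V)$ with $|V|=m$ such that
$\diam P_0\in[r_0,D]$ and $\diam P_v\in[r,D]$ for $v\in V$. The sum of
$w(A)q^{-aN}$ over these pairs is at most
$C^{m+1}D^{2m}\hat\beta(r_0,D)\hat\beta(r,D)^m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $p>0$. Let $Q_v$ consist of $v$ and the sites examined
from those sites of $A$ whose last ancestor in $V\cup\{0\}$ is $v$. Then
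$Q_v\cap A=P_v$ and $Q_v\subseteq\bar P_v$, and the sets $Q_v\setminus A$
partition $\partial A$. In particular $N=\sum_v|\bar P_v\setminus Q_v|$.

Independently for each $v$, take the configuration that equals the
indicator of $A$ on $Q_v$ and is distributed as $\PP_p$ elsewhere. Let
$X_v\supseteq P_v$ be the cluster of $v$ in it. Put $e_v=|X_v|-|P_v|$ and
$E=\sum_ve_v$, so that $\E E\ge pN$. A possible outcome $(X_v)$ has
probability
\[
 p^Eq^{\sum_v|\partial X_v|-|\partial A|}
 =\frac{e^{-\zeta E}\prod_vw(X_v)}{z^mw(A)} .
\]
Define $a$ by $q^{-a}=e^{\zeta p/2}$. Jensen's inequality gives
\begin{equation}\label{complete}
 w(A)q^{-aN}\le w(A)\,\E e^{\zeta E/2}
 =z^{-m}\sum_{(X_v)}e^{-\zeta E/2}\prod_vw(X_v),
\end{equation}
where the sum is over possible outcomes. Each outcome is an assembly, and
it determines $(A,V)$: rerun the search, and consult $X_v$ whenever the
last ancestor in $V\cup\{0\}$ of the current site is $v$. So no assembly
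is counted twice when (\ref{complete}) is summed over $(A,V)$. For $p=0$
the same holds with $X_v=P_v$, $E=0$ and $a=\zeta=1$.

Part (i) follows from Lemma \ref{l-ass}, since the assembly has size
$n+m+E$ and $(1+E/m)^{4m}\le C^me^{\zeta E/4}$.

For (ii) we encode the assembly differently. There are at most $4^m$
rooted plane trees. The left endpoint of each $P_v$, $v\in V$, has at
most $(4D+1)^2$ positions relative to that of the parent piece. It is one
of the first $e_v+1$ sites of $X_v$ in lexicographic order. Together with
the shapes of the $X_v$, these data place every $X_v$ in the plane. It
remains to locate each cut $v$ in $X_v$. A cut is covered by at least two
of the animals. Since their union contains $A$, there are at most
$2(m+E)$ pairs consisting of one of the animals and a multiply covered
site of it. So there are at most $\binom{2m+2E}m\le C^me^{\zeta E/8}$
choices. Finally, $e_v\ge\diam X_v-D$, and
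\[
 \sum_{X\in\cA:\,\diam X\ge r}w(X)\sum_{k\ge(\diam X-D)_+}
 (k+1)e^{-3\zeta k/8}\le C\hat\beta(r,D),
\]
because $\beta(0,R)\le(R+1)^2$. This proves (ii).
\end{proof}

\begin{lemma}[Decomposition]\label{l-dec}
For every $A\in\cA$ and integer $R\ge1$, there is a collection of sets
$V$ with $\sum_VR^{-|V|}=1$, for each of which all pieces have diameter
at most $4R$, and all pieces except possibly $P_0$ have diameter at least
$R$.
\end{lemma}

\begin{proof}
Call a site \emph{far} if it has a descendant at distance at least $2R$.
If there is a far site, select by a fixed rule one with no far strict
descendant, say $u$. Select also a descending path from $u$ to a site at
distance $2R$. The $R$ sites following $u$ on this path have limbs of
diameter in $[R,4R]$. Choose one of them uniformly, make it a cut, delete
its strict descendants, and repeat until no site is far.

The final set $V$ determines the choices. Indeed, the first choice is the
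deepest of the first $R$ candidates that lies in $V$, and so on. Hence
each outcome $V$ has probability $R^{-|V|}$.
\end{proof}

\begin{lemma}[First lower bounds]\label{l-first}
For large $R$ and $n$,
\[
 \beta(R,8R)\ge c/R,\qquad b_n\ge\exp(-Cn^{3/4}\log n).
\]
\end{lemma}

\begin{proof}
By Lemmas \ref{l-dec} and \ref{l-cut}(ii),
\[
 b_n\le C\hat\beta(0,4R)\sum_{m+1\ge n/(4R+1)^2}
 \big(CR\,\hat\beta(R,4R)\big)^m .
\]
Since $b_n^{1/n}\to1$, we must have $CR\hat\beta(R,4R)\ge1$, which gives
the first bound. Taking $R=\lfloor n^{1/4}\rfloor$, we obtain a size
$k\in[R,(8R+1)^2]$ with $b_k\ge cR^{-3}$. Then
$b_n\ge b_k^{\lfloor n/k\rfloor}b_1^k$ gives the second bound.
\end{proof}

\subsection{The two halves of an animal}

\noindent{\bf Proof of Theorem \ref{t-info}.}
Put $F=F_T$. We will let $A_T$ grow at random, one scale at a time, and
show that each step raises the conditional entropy of $F$ by a constant.

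Write $\Phi_t=(A_t,\gamma_t)$. By (\ref{her}), $\Phi_t$ determines
$\Phi_y$ for $y\le t$. Put $m(x,y)=|A_y|-|A_x|$ for $x<y$. This is the
number of strict descendants of $\gamma_x$ in $A_y$. For a power of two
$s$, let
\[
 [t]_s=s(\lfloor t/s\rfloor-1)\in(t-2s,t-s].
\]
Then $[t]_{2s}$ is smaller than $[t]_s$ and is a function of it.

We use the following fact repeatedly. If $D$ is independent of $(U,T)$
and $|D|\le R^{2/3}$, then the laws of $(U,T+D)$ and $(U,T)$ are at total
variation distance $O(R^{-1/3})$. Replacing $T$ by $T+D$ therefore
changes conditional entropies of sites of $U$, and means of variables of
size $O(\log R)$, by $o(1)$. All error terms below are uniform in the law
of $U$.

\medskip\noindent{\it Step 1: choice of scales.}
Let $J\ge16$ be a power of two, and let $h_x(y)=H(\gamma_x\mid\Phi_y)$.
Given $s$, put $x_0=[T]_s$ and $x_1=x_0+3s$. Let $X-x_0$ be uniform on
the integers in $(Js/2,Js]$ and independent of everything else. Define
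\[
 f(s)=\E\log m(T,T+s),\quad g(s)=H(\gamma_{x_0}\mid A_T),\quad
 i(s)=\E\big[h_X(x_0)-h_X(x_1)\big].
\]
Along powers of two, $f$ is non-decreasing and $g$ is non-increasing.
Both lie in $[0,3\log R]$.

Write $h_X(x_0)-h_X(x_1)$ as a sum of the non-negative increments
$h_X(y)-h_X(y+1)$. A given increment $h_x(y)-h_x(y+1)$ occurs with
probability at most $3\cdot(8s/R)\cdot2/(Js)$, and only if
$x-y\in(Js/4,Js]$. The latter holds for at most two values of $s$. For
fixed $x$ the increments add up to at most $\log(17R)$. Hence
$\sum_si(s)\le96J^{-1}\log(17R)$.

By Markov's inequality there is an absolute constant $C_0$ such that, for
large $R$, at least $\frac14\log_2R$ powers of two $s\in[4,\sqrt R]$
satisfy
\begin{equation}\label{scales}
 f(8s)-f(s/2)\le C_0,\quad g(s)-g(4Js)\le C_0\log J,\quad i(s)\le C_0/J .
\end{equation}
Now choose $J\ge128C_0$, then $\delta$, then $\kappa\in(0,1)$, then
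$\Theta\ge32J$, so that
\begin{equation}\label{const}
 \frac14\log\frac1{2\delta}\ge C_0\log J+7,\qquad
 \frac{C_0+1}{\log(1/\kappa)}\le\frac\delta2,\qquad
 \frac{160J}{\Theta\kappa^2}\le\frac\delta2 .
\end{equation}
Select scales $s_1<\dots<s_k$ satisfying (\ref{scales}), with
$s_{j+1}\ge\Theta s_j$ and $k\ge c\log R$.

\medskip\noindent{\it Step 2: the growth process.}
Let $\mathbb Q_j$ be the law of $(U,T,D)$, where $D$ is independent of
$(U,T)$ and is distributed as $\sum_{l<j}\xi_lJs_l$, with independent
Bernoulli$(\delta)$ variables $\xi_l$. Under $\mathbb Q_j$ we have
$0\le D\le s_j$, and $D\le2Js_{j-1}$ if $j\ge2$.

We construct triples $(U^j,T^j,D^j)$ with law $\mathbb Q_j$, starting
from $(U,T,0)$. Put
\[
 A^j=A_{T^j+D^j}(U^j),\qquad v^j=\gamma_{[T^j]_{s_j}}(U^j).
\]
Given everything constructed so far, sample $(U',T',D')$ from
$\mathbb Q_j$, conditioned to produce the same pair $(A^j,v^j)$. Let
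\[
 A'=A_{T'+D'+Js_j}(U')\supseteq A^j .
\]
With a fresh Bernoulli$(\delta)$ variable $\xi$, set
$(U^{j+1},T^{j+1},D^{j+1})=(U',T',D'+\xi Js_j)$. This triple has law
$\mathbb Q_{j+1}$. Moreover, $A^{j+1}=A^j$ if $\xi=0$, and $A^{j+1}=A'$
if $\xi=1$.

Fix $j$ and write $s=s_j$. The abscissa of $v^j$ is $[T^j]_s$. So, by
induction and (\ref{her}),
\begin{equation}\label{common}
 [T']_s=[T^j]_s=x_0,\qquad
 \Phi_{x_0}(U')=\Phi_{x_0}(U^j)=\Phi_{x_0}(U).
\end{equation}
For $A\in\{A^j,A'\}$, let $v(A)$ be the last common ancestor in $A$ of
the sites of $A\cap F$. Let $y(A)$ be the largest abscissa of an ancestor
of $v(A)$. The set $A\cap F$ contains $\gamma_T(U)$ and is disjoint from
$A_{x_0}(U)$. Hence $v(A)$ lies on $\gamma(U)$ between $v^j$ and
$\gamma_T(U)$, and
\begin{equation}\label{yrange}
 x_0\le y(A)\le T<x_0+2s .
\end{equation}

\medskip\noindent{\it Step 3: the cost of growing.}
Under $\mathbb Q_j$, the difference $[T+D]_s-[T]_s$ is $0$ or $s$.
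Therefore
\[
 H(v^j\mid A^j)\le g(s)+\log2+o(1).
\]
Also, $[T+D+Js]_{4Js}$ is smaller than $[T]_s$, and takes at most two
values when $[T]_s$ is given. Therefore
\[
 H(v^j\mid A')\ge g(4Js)-\log2-o(1).
\]
By (\ref{yrange}), $H(v^j\mid A',F)\le\log2$. Finally, $A'$ and $F$ are
conditionally independent given $(A^j,v^j)$. For large $R$ we obtain
\begin{align}
 H(F\mid A')&=H(F\mid A',v^j)+H(v^j\mid A')-H(v^j\mid A',F)\notag\\
 &\ge H(F\mid A^j)-H(v^j\mid A^j)+H(v^j\mid A')-\log2\notag\\
 &\ge H(F\mid A^j)-C_0\log J-3 .\label{cost}
\end{align}

\medskip\noindent{\it Step 4: the new backbone meets $F$.}
Write $\gamma=\gamma(U)$ and $\gamma'=\gamma(U')$, and stop both paths on
reaching abscissa $X$. The stopped path $\gamma'$ lies in $A'$. We claim
that
\begin{equation}\label{hit}
 \PP(\gamma'\cap F\ne\varnothing)\ge3/8 .
\end{equation}

Suppose that $\gamma'$ avoids $F$. The path $\gamma$ up to $\gamma_T$ and
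the path $\gamma'$ both descend from the root in the tree of $A'$, and
the rest of $\gamma$ lies in $F$. So the two paths coincide up to a
strict ancestor of $\gamma_T$ and are disjoint afterwards. Prolong their
common part from $0$ to $(-1,0)$. If they are stopped at abscissa
$x\in\{x_1,X\}$, they form a tripod in the strip $[-1,x]\times\mathbb R$,
with its three feet on the boundary. The cyclic order of the feet is the
cyclic order of the legs at the branch point. Hence $\gamma_X\ne\gamma'_X$,
and these two sites are in the same vertical order as $\gamma_{x_1}$ and
$\gamma'_{x_1}$.

Condition on $x_0$, $X$, $\Phi_{x_1}(U)$ and $\Phi_{x_1}(U')$. Since $T$
and $T'+D'$ are at most $x_1$, the construction in Step 2 looks at $U$
and $U'$ only through $\Phi_{x_1}$. Thus $\gamma_X$ and $\gamma'_X$ are
conditionally independent, and each has the original conditional law
given its own $\Phi_{x_1}$. By Pinsker's inequality, each of these laws
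is at mean total variation distance at most $\sqrt{i(s)/2}\le1/16$ from
the conditional law given $\Phi_{x_0}$. The latter law is the same for
both paths, by (\ref{common}). Two independent samples from one law are
in a prescribed strict order with probability at most $1/2$. This proves
(\ref{hit}).

\medskip\noindent{\it Step 5: detecting the growth.}
Let $u(A)$ be the first site of abscissa $y(A)-s$ on the path from $0$ to
$v(A)$. Say that $A$ \emph{passes} if $v(A)$ has at least $\kappa$ times
as many strict descendants in $A$ as $u(A)$ has. This is a function of
$(A,F)$.

Consider $A'$, and put $t=T'+D'$. If $\gamma'$ meets $F$, then $v(A')$
lies on $\gamma'$. It also lies in $A^j$, so it is an ancestor of
$\gamma'_t$. It thus has at least $m(t,t+Js)$ strict descendants, where
$m$ refers to $U'$. By (\ref{common}) and (\ref{yrange}), $u(A')$ has at
most $m(t-4s,t+Js)$ strict descendants. So $A'$ then passes unless
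$m(t,t+4s)<\kappa\,m(t-4s,t+4s)$. By Markov's inequality and
(\ref{scales}), this exception has probability at most
$(C_0+1)/\log(1/\kappa)\le1/8$. Hence
\begin{equation}\label{pass1}
 \PP(A'\text{ passes})\ge1/4 .
\end{equation}

Now consider $A^j$. The animal $A^1$ does not pass, because $v(A^1)$ is a
leaf. For $j\ge2$, put $t=T^j+D^j$ and $s'=4Js_{j-1}\le s/8$, and let $m$
refer to $U^j$. By Step 2 at stage $j-1$, the site $v(A^j)$ is a
descendant of $v^{j-1}=\gamma_x(U^j)$, where $x=[T]_{s_{j-1}}\in[t-s',t]$.
Also $y(A^j)-s\le T-s\le x-s/2$. So $A^j$ can pass only if
$m(t-s',t)\ge\kappa\,m(t-s/2,t)$.

As above, $m(t-s/2,t)\ge\kappa\,m(t-s/2,t+s/2)$ outside an event of
probability $\delta/2$. Furthermore,
\[
 \E\frac{m(t-s',t)}{m(t-s/2,t+s/2)}\le\frac{40s'}s .
\]
To see this, divide $[0,R]$ into at most $5R/s$ blocks of length $s/4$.
Write the numerator as a sum of terms $m(y,y+1)$, and bound the
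denominator below by the total of these terms over the block containing
$y$. The sum of the ratios over all $t$ is then at most $5Rs'/s$, and
each value of $t$ has probability at most $8/R$. By Markov's inequality
and (\ref{const}),
\begin{equation}\label{pass0}
 \PP(A^j\text{ passes})\le\delta .
\end{equation}

\medskip\noindent{\it Step 6: conclusion.}
By (\ref{pass1}) and (\ref{pass0}), $A^{j+1}$ passes with probability at
most $2\delta$, and with probability at least $1/4$ given $\xi=1$. The
data processing inequality gives
\[
 I(\xi;A^{j+1},F)\ge\delta\Big(\frac14\log\frac1{2\delta}-\log2\Big).
\]
On the other hand $I(\xi;A^{j+1})=o(1)$, because the laws of $A^j$ and
$A'$ are at total variation distance $o(1)$. With (\ref{cost}) and
(\ref{const}), we conclude that
\begin{align*}
 H(F\mid A^{j+1})&=(1-\delta)H(F\mid A^j)+\delta H(F\mid A')
 +I(\xi;F\mid A^{j+1})\\
 &\ge H(F\mid A^j)+\delta .
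\end{align*}
Summing over $j$ gives $H(F)\ge H(F\mid A_T)+k\delta$. \qed

\bigskip\noindent{\bf Proof of Proposition \ref{p-slack}.}
Let $\cF$ consist of the animals in $\cA$ with width at least $R$ and
diameter at most $8R$. By Lemma \ref{l-first} and symmetry,
$w(\cF)\ge c/R$. Give $U$ the law proportional to $w$ on $\cF$, and cut
it at $\gamma_T$. Both pieces have diameter in $[R/4,8R]$. Put
$M=R\hat\beta(R/4,8R)$. Lemma \ref{l-cut}(ii) with $m=1$ gives
$\E q^{-aN}\le CM^2$, and hence $a\log(1/q)\,\E N\le2\log M+C$.

The pair $(A_T,F_T)$ determines $(U,T)$. By (\ref{prod}),
\begin{align*}
 H(A_T,F_T)+\E\log\big(w(A_T)w(F_T)\big)
 &\ge\log\big(cRw(\cF)\big)-\log(1/q)\,\E N\\
 &\ge-C-\tfrac2a\log M .
\end{align*}
For any random animal, the entropy plus the mean log-weight is at most
the logarithm of the total weight of its possible values. Since the left
endpoint of $F_T$ has at most $CR^2$ positions,
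\[
 H(A_T)+H(F_T)+\E\log\big(w(A_T)w(F_T)\big)\le2\log M+C .
\]
Subtracting gives $I(A_T;F_T)\le(2+2/a)\log M+C$. Now apply Theorem
\ref{t-info}. \qed

\subsection{Construction of hairs}

\begin{definition}[Seams]
A horizontal edge $\{x,x'\}$ in an animal $Z$, with $x'=x+(1,0)$, is a
\emph{seam} if its removal splits $Z$ into two components $X\ni x$ and
$Y\ni x'$ such that
\begin{enumerate}
\item[(i)] in every row, $X$ lies to the left of $Y$;
\item[(ii)] the sets $\overline{X\setminus\{x\}}$ and
$\overline{Y\setminus\{x'\}}$ are disjoint.
\end{enumerate}
Vertical seams are defined by exchanging the coordinates. We let
$\sigma(Z)$ be the largest number of seams, of either kind, that separate
two sites of $Z$.
\end{definition}

A seam of $Z$ is a seam of every animal $Z'\subseteq Z$ that contains it.
By (ii), $w(Z)\le Cw(X)w(Y)$. By (i), $Z$ is determined by the shapes of
$X$ and $Y$ and their vertical offset.

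Conversely, let $X$ and $Y$ be animals with a common row. Translate $Y$
horizontally to the leftmost position in which $\bar Y$ lies strictly to
the right of $\bar X$ in every row. Some row then contains adjacent sites
$x\in\partial X$ and $x'\in\partial Y$; take the lowest such row. The
\emph{join} is $X*Y=X\cup\{x,x'\}\cup Y$, and $\{x,x'\}$ is its
\emph{link}. The link is a seam, and
\[
 w(X*Y)\ge c\,w(X)w(Y),\qquad\sigma(X*Y)\le\sigma(X)+\sigma(Y)+3 .
\]
The join and its link determine $X$ and $Y$.

Select by a fixed rule a leftmost, a rightmost, a lowest and a highest
site of each animal, and call them its \emph{extreme sites}.

\begin{lemma}[Joining]\label{l-join}
Let $\cX,\cY\subseteq\cA$, with $\sigma\le k$ on $\cY$, where $k\ge1$.
Suppose that, for each pair $(X,Y)$, at least $t$ vertical offsets are
given for which both $X$ and $Y$ contain an extreme site of $X*Y$. Then
the resulting family of joins has weight at least $c\,w(\cX)w(\cY)t/k$.
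\end{lemma}

\begin{proof}
On the way from an extreme site in $Y$ to one in $X$, the link is among
the first $k+2$ seams. So each join arises in at most $12(k+2)$ ways.
\end{proof}

If $X$ and $Y$ have height at least $r$, with $r$ large, we can
\emph{stack} $Y$ on $X$. This means that we put the bottom row of $Y$
between $0$ and $r/4$ rows below the top row of $X$, and join. The lemma
applies with $t=r/4$.

Suppose that a finite family $\cY$ has heights at least $r$ and
$\sigma\le k$. The stacks of $m$ of its members have weight at least
$w(\cY)(cw(\cY)r/k)^{m-1}$. Their diameter is $O(m)$, so their weight is
$O(m^2)$. Letting $m\to\infty$ gives
\begin{equation}\label{stack}
 w(\cY)\le Ck/r .
\end{equation}
We now find scales at which this bound is attained.

\begin{lemma}[Good scales]\label{l-good}
There are an integer $\Lambda\ge2$ and numbers
$\Delta_j\in\{0\}\cup[1,\infty)$ with
\begin{equation}\label{sumdelta}
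 j-C\le\Delta_1+\dots+\Delta_j\le Cj\qquad(j\ge1)
\end{equation}
such that the following holds whenever $\Delta_j>0$. With $r=\Lambda^j$,
there are an integer $k\ge1$ and families $\cY,\cG\subseteq\cA$, of
height at least $r$ and diameter at most $\Lambda r$, such that
\[
 \sigma\le4k\text{ on }\cY,\qquad w(\cY)\ge ck/r,\qquad
 w(\cG)\ge ce^{\Delta_j}k/r .
\]
\end{lemma}

\begin{proof}
Let $W(r,k)$ be the weight of the animals in $\cA$ with diameter at most
$r$ and $\sigma\ge k$. An animal with $\sigma\ge4k$ has $k$ seams that
leave $\sigma\ge k$ on both sides. Given the two sides, there are $O(r)$
choices of direction and offset. So $kW(r,4k)\le C_1rW(r,k)^2$ for some
constant $C_1$. With $\chi(r,k)=C_1rW(r,k)/k$, this implies
\begin{equation}\label{square}
 \chi(r,4k)\le\chi(r,k)^2 .
\end{equation}

We also claim that, if $\chi(r,k)>1/2$, then
\begin{equation}\label{band}
 w\big(\{\diam\le r,\ k\le\sigma<4k\}\big)\ge\frac k{4C_1r}.
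\end{equation}
Indeed, define $\chi_n$ like $\chi$, but using only animals with at most
$n$ sites. Take the least $n$ with $\chi_n(r,k)>1/2$. Both sides of a
seam are smaller than the whole animal. So the animals with
$\sigma\ge4k$ contribute at most $\chi_{n-1}(r,k)^2\le1/4$ to
$\chi_n(r,k)$, which proves (\ref{band}).

Let $K(r)$ be the least $k\ge1$ with $\chi(r,k)\le1/2$. It is
non-decreasing in $r$ and at most $(r+1)^2$. Split the animals with
diameter in $[R/4,16R]$ according to whether $\sigma\ge K(16R)$. The
definition of $K$, together with (\ref{stack}) and symmetry, gives
$\beta(R/4,16R)\le CK(16R)/R$. By Proposition \ref{p-slack}, therefore,
$K(r)\ge cr^\eps$.

Take $\Lambda=2^{2^i-3}$ and $\Gamma=4^i$, with $i$ so large that
$\eps\log\Lambda\ge\log\Gamma+2$. For $r=\Lambda^j$, put $k=\Gamma K(r)$.
Let $\Delta_j=\log(K(\Lambda r)/k)$ if this is at least $1$, and
$\Delta_j=0$ otherwise. Telescoping gives (\ref{sumdelta}).

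Suppose that $\Delta_j>0$. By (\ref{square}), $\chi(r,k)\le2^{-2^i}$. So
for every $k'\ge k$, the animals of diameter at most $r$ contribute at
most $1/8$ to $\chi(\Lambda r,k')$. On the other hand
$\chi(\Lambda r,k')>1/2$ for $k\le k'<K(\Lambda r)$. Applying
(\ref{band}) to $(\Lambda r,k)$ gives a family with the properties of
$\cY$, except that its diameters, rather than its heights, exceed $r$.
Taking $k'=K(\Lambda r)-1$ does the same for $\cG$. By symmetry, at least
half of each weight comes from animals of height at least $r$.
\end{proof}

We call $r=\Lambda^j$ \emph{good} if $\Delta_j>0$. At a good scale, a
family is \emph{ample} if its members have diameter at most $Cr$ and
$\sigma\le Ck$, and its weight is at least $k/(Cr)$, with $C$ independent
of the scale. Lattice symmetries preserve this property. So does joining
two ample families with $t\ge cr$ offsets, as in Lemma \ref{l-join}.

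\begin{lemma}[Bars]\label{l-bars}
There is a constant $m\in100\mathbb N$ such that the following holds at
all large good scales, with $\ell=m^2r\ge100\Lambda r$. For $i=1,2,4$
there is an ample family $\cB_i$ whose members have width at most
$\ell/100$ and height within $\ell/100$ of $i\ell$.
\end{lemma}

\begin{proof}
Stack $m$ members of $\cY$. This gives an ample family of \emph{blocks},
of height at least $3mr/4$ and diameter at most $2m\Lambda r$. Pass to an
ample subfamily in which the vector from the lowest to the highest site
is within $r$ of a fixed vector $(a_1,a_2)$. Now stack $t\le6m$ blocks,
taken alternately from this subfamily and from its mirror image in a
vertical line.

Each of these joins links the top member of one block to the bottom
member of the next. So the highest site of one block is within
$O(\Lambda r)$ of the lowest site of the next. The horizontal
displacements $\pm a_1$ of consecutive blocks cancel. Hence the stack has
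width $O(m\Lambda r)$ and height $ta_2+O(m\Lambda r)$, with absolute
implied constants. Take $t=\lfloor i\ell/a_2\rfloor$ and $m$ large.
\end{proof}

A \emph{hair} is a join $(Y_1*Y_2)*Y_3$ of the following three parts. We
describe them in units of $\ell$, with the centre of $Y_1$ as origin.
Each position is accurate to within $1/10$.
\begin{itemize}
\item The \emph{pole} $Y_1\in\cB_4$ occupies $\{0\}\times[-2,2]$.
\item The \emph{arm} $Y_2$ is of one of two types. A \emph{low} arm is a
rotated member of $\cB_2$, occupying $[0,2]\times\{-1/2\}$. A \emph{high}
arm is the join of a rotated member of $\cB_1$ and a member of $\cB_2$,
occupying $([0,1]\times\{1/2\})\cup(\{1\}\times[-1,1])$. By Lemma
\ref{l-join}, each type forms an ample family. For each arm we allow $r$
vertical offsets.
\item The \emph{tail} $Y_3\in\cG$ has $r$ allowed offsets, in each of
which it covers the row of a rightmost site of $Y_1*Y_2$.
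\end{itemize}
The lowest site of a hair is in its pole. The rightmost site of
$Y_1*Y_2$ is in the arm, and that of the hair is in the tail. Everything
in a hair lies in the rows of the pole, and not to the left of it. So,
when a hair is joined to an animal $P$, the position of the pole and of
the new link are the same as in $P*Y_1$.

\subsection{Proof of Theorem \ref{t-main}}

Let $\rho$ be large and $A\in\cD_{n,\rho}$. The exponent $\alpha$ is
fixed in Step 5, and the constants before that do not depend on it. All
choices are made by fixed rules. We write $S^t$ for the set of sites
within distance $t$ of a set $S$.

\medskip\noindent{\it Step 1: the dense region.}
Let $S\subseteq A$ be the set of sites violating (\ref{sparse}), and let
$d=\lceil\rho^{1/5}\rceil$. Consider the disjoint layers
$S^{t+d}\setminus S^t$ with $t\in\rho+d\mathbb N$ and $t\le2\rho$. One of
them contains at most $n\rho^{-3/4}$ sites of $A$. For that $t$, put
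$X_0=A\cap S^t$ and $X=A\cap S^{t+d}$.

Take a maximal subset of $S$ whose points are at mutual distance more
than $2\rho$. If it has $b$ points, then
$|X|\ge b\rho^2(\log\rho)^{-\alpha}$ and $|X^\rho|\le Cb\rho^2$. Hence
\begin{equation}\label{dense}
 |X^\rho|\le C(\log\rho)^\alpha|X| .
\end{equation}

\medskip\noindent{\it Step 2: pieces and slots.}
Fix a good scale $r=\Lambda^j$ in $[e^{\sqrt{\log\rho}},\rho^{1/20}]$,
and put
\[
 h=\lceil C_2\Delta_j^{-1}\log r\rceil,\qquad L=5h\ell,
\]
where $C_2$ is a large constant. Since $\Delta_j\le C\log r$, we may
assume that $h\ge10^6$. For large $\rho$ we have $L\le r^2$.

Take one decomposition from Lemma \ref{l-dec} with $R=L$. Call a piece
other than $P_0$ \emph{active} if it meets $X_0$, and let $m$ be the
number of active pieces. Active pieces lie in $X$. From
$(m+1)(4L+1)^2\ge|X_0|\ge ne^{-\sqrt{\log\rho}}$ we get
\begin{equation}\label{mlow}
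 m\ge3n\rho^{-1/4}\ge|X\setminus X_0|,\qquad m\ge nr^{-6}.
\end{equation}
In particular,
\begin{equation}\label{area}
 |X^{4\ell}|\le CL^2(m+1+|X\setminus X_0|)\le Cmh^2\ell^2 .
\end{equation}
Now discard all cuts that lie in no active piece, and let $V$ be the set
of remaining cuts. The active pieces are unchanged. If $v\in V$, then
either $P_v$ is active or $v\in X\setminus X_0$. So $m\le|V|\le2m$.

Each active piece $P$ has height or width at least $L$. We describe the
first case; in the second, exchange the coordinates. Starting from the
bottom row of $P$, mark off $h$ consecutive strips of $5\ell$ rows,
called \emph{slots}. In each slot, allow every pole $r$ vertical offsets
that centre it in the slot to within $\ell/10$.

A slot is \emph{free} if some positioned pole $Y_1$ has both a low and a
high positioned arm $Y_2$ for which $(P*(Y_1*Y_2))\setminus P$ is
disjoint from $A$. Otherwise the slot is \emph{blocked}. We call the
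scale $r$ \emph{free} for $A$ if at least half of the $mh$ slots are
free.

\medskip\noindent{\it Step 3: free slots produce holes.}
We show that, if $r$ is free for $A$, then
\begin{equation}\label{holes}
 \log\frac{|X^{4\ell}|}{|X^r|}\ge\frac ch .
\end{equation}

Take a free slot, with its pole and two arms. The vertical bar of the
high arm crosses the low arm, so they share a site. Hence the pole, the
arms and their links contain a closed lattice path that follows, to
within $\ell/10$, the four sides of a square of side $\ell$. This path
avoids $A$ and winds around the concentric square of side $\ell/2$. Since
$A$ is connected and has diameter at least $L$, the smaller square
contains no site of $A$.

Choose a point $x$ of the grid $(\ell/10)\Z^2$ nearest to the centre of
the square. The sites of $x+B_{\ell/25}$ lie in $X^{4\ell}\setminus X^r$,
and these boxes are disjoint for distinct $x$. There is also a path from
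$x$ to a neighbour of $P$ that avoids $A$ and stays within distance
$3\ell$ of $x$. It goes straight until it meets the closed path, and then
follows the arms and the pole to the link.

Different slots of one piece give different points $x$. Different pieces
may share a point, and we control this by planarity. Discard the at most
$2m$ slots whose path attaches to $P$ at a cut that is the root of
another piece. Colour the grid with $10^4$ colours, so that points of one
colour are at distance at least $10\ell$. Keep only the slots whose point
has the most frequent colour, and let $b$ be the number of points they
use.

For each such point, the union of its paths is connected. Each active
piece remains connected when the roots of the other pieces are removed
from it. All these connected sets are disjoint. Contracting them gives a
simple planar bipartite graph on $m+b$ vertices, with an edge for each
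remaining slot. Therefore
\[
 10^{-4}(mh/2-2m)\le2(m+b),
\]
and so $b\ge cmh$. Thus $|X^{4\ell}\setminus X^r|\ge cmh\ell^2$, and
(\ref{holes}) follows from (\ref{area}).

\medskip\noindent{\it Step 4: blocked slots are rare.}
Let $\mathcal E_m$ be the set of $A\in\cD_{n,\rho}$ that have $m$ active
pieces and for which $r$ is not free. We show that, if $C_2$ is large,
\begin{equation}\label{peierls}
 w(\mathcal E_m)\le e^{-m}.
\end{equation}

In a blocked slot, every positioned pole has a type of arm for which
every choice of $Y_2$ makes $(P*(Y_1*Y_2))\setminus P$ meet $A$. Add any
tail. The resulting positioned triples satisfy
\[
 \sum w(Y_1)w(Y_2)w(Y_3)\ge ck^3e^{\Delta_j}.
\]
Order all pieces of $(A,V)$ as in the proof of Lemma \ref{l-ass}. In each
blocked slot, half of this sum comes from intersections with earlier
pieces, or half comes from intersections with later pieces. After
possibly reversing the order, the first case holds in at least $mh/4$
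slots. In each of those slots, either do nothing, or join a hair that
meets an earlier piece even without its tail. Joins in different slots
use different rows and do not affect one another.

The \emph{output} is the resulting assembly, together with the direction
of the order and a label on each node. The label says whether the piece
is active and, if so, how its slots are oriented. By (\ref{mlow}), the
assembly has size at most $mr^7$. By Lemma \ref{l-ass}, the outputs have
total weight at most $r^{Cm}$, with $C$ independent of $C_2$.

We recover the pieces and hairs from an output, in the given order.
Suppose that the earlier pieces have been recovered. Let $Z$ be the next
active animal and $P$ the piece from which it arose. Let $E$ be the union
of the earlier pieces, with the cuts in $P$ removed; these cuts are known
from the tree of the assembly. The slots are known, because $Z$ and $P$
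have the same lowest site $o$. Since $P\cap E=\varnothing$, a slot
carries a hair exactly when it meets $Z\cap E$.

In such a slot, take a site $y\in Z\cap E$ separated from $o$ by the
fewest seams of $Z$. Some site of $Z\cap E$ lies in $Y_1*Y_2$ or in the
link to $P$, and $\sigma(Y_1*Y_2)\le Ck$. So either $y$ is the left
endpoint of that link, or the link is among the last $Ck$ seams on the
way from $o$ to $y$. Once this link is known, so is the hair. The link to
the tail is among the first $Ck$ seams from the lowest to the rightmost
site of the hair. The link between pole and arm is then found in the same
way.

Consequently, a procedure that guesses each link uniformly among its
candidates returns any given preimage with $g$ hairs with probability at
least $(Ck)^{-3g}$. The sum of $(Ck)^{-3g}$ over the preimages of one
output is therefore at most one. With (\ref{prod}), this yields
\[
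 \sum_{A\in\mathcal E_m}w(A)q^N\big(1+ce^{\Delta_j}\big)^{mh/4}\le r^{Cm}.
\]
On the other hand, Lemma \ref{l-cut}(i) and (\ref{mlow}) give
\[
 \sum_{A\in\mathcal E_m}w(A)q^{-aN}\le r^{Cm}.
\]
Combine these by H\"older's inequality, with weights $a/(1+a)$ and
$1/(1+a)$. Since $1+ce^{\Delta}\ge e^{c\Delta}$ for $c\le1$,
\[
 w(\mathcal E_m)\le r^{Cm}e^{-c\Delta_jhm}\le r^{(C-cC_2)m}.
\]
Here $c$ and $C$ do not depend on $C_2$, so (\ref{peierls}) follows.

\medskip\noindent{\it Step 5: summing over scales.}
Suppose that every good scale in $[e^{\sqrt{\log\rho}},\rho^{1/20}]$ is
free for $A$. The intervals $[r,4\ell]$ lie in $[0,\rho]$ and have
bounded overlap, and $1/h\ge c\Delta_j/j$. By (\ref{holes}),
\[
 \log\frac{|X^\rho|}{|X|}\ge c\sum_{j_0<j\le j_1}\frac{\Delta_j}j
 \ge c\log\frac{j_1}{j_0}-C,
\]
where $j_0$ is of order $\sqrt{\log\rho}$ and $j_1$ is of order
$\log\rho$. The last inequality follows from (\ref{sumdelta}) by
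summation by parts. Hence $|X^\rho|\ge c(\log\rho)^{\alpha_0}|X|$ for a
constant $\alpha_0>0$. With $\alpha=\alpha_0/2$, this contradicts
(\ref{dense}) for large $\rho$.

So every $A\in\cD_{n,\rho}$ has a good scale in this range that is not
free. By (\ref{mlow}) and (\ref{peierls}),
\[
 w(\cD_{n,\rho})\le C\log\rho\sum_{m\ge3n\rho^{-1/4}}e^{-m}
 \le\exp(-2n\rho^{-1/4}).
\]
This completes the proof. \qed

\subsection{Proof of Theorems \ref{t-density}--\ref{t-cont}}

\noindent{\bf Proof of Theorem \ref{t-density}.}
We have $\mu_n(\cD_{n,\rho})=w(\cD_{n,\rho})/b_n$ and
$n\rho^{-1/4}\ge n^{7/8}$. Apply Theorem \ref{t-main} and Lemma
\ref{l-first}. \qed

\medskip
The remaining proofs use one observation. Let
$A\in\cA_n\setminus\cD_{n,\rho}$, with $\rho$ large and $n\ge\rho^2$.
Cover $A$ by at most $C(\diam A)^2/\rho^2$ squares of diameter $\rho$. A
square containing a site that satisfies (\ref{sparse}) holds at most
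$\rho^2(\log\rho)^{-\alpha}$ sites of $A$. At least half of the sites
satisfy (\ref{sparse}), so
\begin{equation}\label{cover}
 n\le C(\diam A)^2(\log\rho)^{-\alpha}.
\end{equation}

\medskip\noindent{\bf Proof of Theorem \ref{t-diam}.}
The first claim follows from Theorem \ref{t-density} and (\ref{cover})
with $\rho=\lfloor\sqrt n\rfloor$. In any subsequential limit, the origin
violates (\ref{sparse}) with probability at most $e^{-\sqrt{\log\rho}}$.
This is summable along $\rho=2^i$, and the Borel--Cantelli lemma gives
the second claim. \qed

\medskip\noindent{\bf Proof of Theorem \ref{t-max}.}
Consider percolation on all of $\Z^2$. For $A\in\cA$, the probability
that $x+A$ is a cluster equals $e^{-\zeta|A|}w(A)$. Put
\[
 k_0=\big\lceil\big(2\log n-(\log n)^{4/5}\big)/\zeta\big\rceil .
\]
The box $B_n$ contains $cn^2/k_0^2$ disjoint translates of $B_{k_0}$.
Independently for each of them, the centre is the left endpoint of a
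cluster of size $k_0$ with probability $e^{-\zeta k_0}b_{k_0}$. By Lemma
\ref{l-first}, $\PP_p(\mathcal M_n\ge k_0)\to1$.

The probability that a cluster of size at least $k_0$ meets
$B_n\setminus B_{n-1}$ is at most $Cn\sum_{k\ge k_0}ke^{-\zeta k}=o(1)$.
So, with probability tending to one, the maximal clusters of $B_n$ are
clusters of $\Z^2$. Finally, by (\ref{cover}) and Theorem \ref{t-main},
the expected number of clusters in $B_n$ with some size $k\ge k_0$ and
diameter less than $\sqrt k(\log k)^{\alpha/3}$ is at most
\[
 |B_n|\sum_{k\ge k_0}e^{-\zeta k-k^{7/8}}=o(1).
\]
This proves the theorem. \qed

\medskip\noindent{\bf Proof of Theorem \ref{t-cont}.}
Take $\rho=\lfloor h^{-4}\rfloor$. By (\ref{cover}), for large $n$ an
animal in $B_n$ with $k>C(\log\rho)^{-\alpha}|B_n|$ sites is a translate
of a member of $\cD_{k,\rho}$. By Theorem \ref{t-main}, the sum of
$e^{h|A|}w(A)$ over such animals is at most $|B_n|\sum_ke^{-hk}$, with
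$k$ in that range. This tends to zero, while the normalizing constant is
at least $w(\{0\})$. \qed

\end{document}
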